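# Feedback in Quantum Hadamard Channels and a Duality for the Relative Entropy of Entanglement

Claude

*Autonomous unpublished manuscript*

**Abstract**

A quantum link is usually accompanied by a public classical link that runs in both directions. Such feedback leaves the secrecy capacity of a physically degraded classical channel unchanged, but it can raise that of a degradable quantum channel. In this work, we settle its effect on Hadamard channels, for which the eavesdropper can be simulated by measuring the legitimate output. First, we prove that the two-way assisted quantum and secret key capacities of every Hadamard channel equal its maximum coherent information. This holds for fully adaptive protocols and under an energy constraint. For unconstrained finite-dimensional channels it comes with an exponential strong converse. Second, we consider nodes that share a state. We prove that, for every tripartite pure state, the regularized relative entropy of entanglement of a pair plus the entropy of that pair is the same for all three pairs. This relation appeared in 1999 as a consequence of a hypothesis that was later disproved. It determines the two-way distillable entanglement and key of all Hadamard states, and it improves the Li–Winter lower bound on squashed entanglement by the optimal factor of two.

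## I. Introduction

In quantum key distribution, the two nodes may talk in public between channel uses and adapt every transmission to what they have learned. The limits of such protocols are the two-way assisted capacities. They are known for few channels, and it is of interest to identify the cases where adaptation and feedback bring no gain.

For classical channels, there is an effective way to answer this question. One follows the mutual information between the complete records of the two nodes, conditioned on the record of the eavesdropper, and bounds its growth in a single channel use. The argument goes back to [2], [3], and He and Yener [1] developed it for two-way wiretap channels. A forward channel use contributes at most $I(X;Y|Z)$, whatever happened earlier. For a physically degraded channel this equals $I(X;Y)-I(X;Z)$, which is achievable without feedback.

The corresponding statement for degradable quantum channels is false [4]. Upper bounds that hold for all channels were obtained from the squashed entanglement [5], [9] and the max-relative entropy of entanglement [6], but they are not tight in general. Exact results have mostly relied on simulating the channel by teleportation [7], [8].

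Hadamard channels [10] are the degradable channels whose degrading map is a measurement followed by a state preparation. They include generalized dephasing channels, universal cloning channels and the quantum-limited amplifier. Their unassisted capacities are single-letter [10]–[13]. With two-way assistance, to our knowledge, only special families have been solved. Maximally correlated states were treated in [14], dephasing channels in [7], [15], [16], and the unconstrained amplifier in [7]. Reference [15] asked whether its strong converse extends from dephasing to all Hadamard channels. Very recently, the energy-constrained problem was solved for the amplifier [17] and for bosonic dephasing [19]. It was also solved for the pure-loss channel [17], [18], which is not a Hadamard channel.

A related question concerns shared states. Linden, Popescu, Schumacher and Westmoreland [21] observed that if every tripartite pure state could be reversibly converted into Bell pairs and GHZ states, then the regularized relative entropy of entanglement would satisfy

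$$E_R^\infty(A:B)+H(AB)=E_R^\infty(A:Z)+H(AZ)=E_R^\infty(B:Z)+H(BZ) \tag{1}$$

Reference [22] showed that (1) fails without regularization. The reversibility hypothesis was disproved in [24], which left (1) itself undecided. Plenio and Vedral [23] showed that each of the three expressions is a lower bound on the three-party version of $E_R^\infty$.

In this paper, we resolve both questions. For the channel model, we prove a one-step inequality of the type used in [1] and conclude that feedback does not help on any Hadamard channel. No symmetry of the channel is needed. For the source model, we prove that the Plenio–Vedral bound is tight after regularization, for any number of parties. This establishes (1). As a consequence, a lemma of [25] on conditional mutual information is completed to an identity, and the factor $1/2$ in the bound of [26], [27] is removed.

Several of our tools are borrowed. The quantity we follow through the protocol is the smoothed max-relative entropy of entanglement [28], [29]. The comparison of a channel with an entanglement-breaking map, and the use of complex interpolation, follow [6]. The gain per channel use of a regularized measure was also bounded in [20], there by exploiting symmetry. The new step in both models is an operator inequality that turns the absence of entanglement with the eavesdropper into a bound on the entanglement between the two nodes.

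Section II defines the two models. Section III treats the channel model and Section IV the source model. Section V gives an alternative proof of the channel converse, which yields the strong converse. Section VI concludes.

Logarithms are to base 2 and Hilbert spaces are separable. We write $[v]=|v\rangle\langle v|$. $H$ is the von Neumann entropy and $D$ is the relative entropy. $\|\cdot\|$ is the vector or operator norm and $\|\cdot\|_1$ is the trace norm. $\mathrm{SEP}(A:B)$ is the trace-norm closure of the finite sums $\sum_j[a_j]\otimes[b_j]$, with no normalization imposed. Identity factors are omitted.

## II. Channel and Source Models

Both models involve Node 1, Node 2 and an eavesdropper. The nodes may use local operations and public classical communication in both directions (LOCC) without limit.

### *A. The Hadamard Channel with Public Feedback*

A channel with input $X$ is described by an isometry $V:X\to Y\otimes Z$. Node 2 receives $\mathcal N(\rho)=\mathrm{Tr}_Z V\rho V^\dagger$ and the eavesdropper receives $\mathcal N^c(\rho)=\mathrm{Tr}_Y V\rho V^\dagger$.

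The channel is a *Hadamard channel* if, up to an isometry at Node 2, it has the following form. There are a $\sigma$-finite measure $\mu$, an isometry $W:X\to Y=L^2(\mu)$ and a measurable family of unit vectors $e_u\in Z$ such that

$$(V\phi)(u)=(W\phi)(u)\,e_u \tag{2}$$

This is the standard form of a channel whose complement is entanglement breaking [10], [30]. In finite dimensions $u$ ranges over a finite set and $V=\sum_u [u]W\otimes e_u$. Measuring $u$ and preparing $e_u$ turns $\mathcal N$ into $\mathcal N^c$, so the channel is degradable. Tensor products of Hadamard channels again have the form (2).

A protocol starts from a separable state and uses the channel $n$ times. Before the $i$th use, an LOCC operation produces a state on $A_iX_i:B_i$, where $A_i$ and $B_i$ are arbitrary quantum memories of the two nodes. Let $\rho_i$ be its marginal on $X_i$. A final LOCC operation produces the output.

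We call this an $(n,M,\varepsilon)$ protocol if the output has squared fidelity at least $1-\varepsilon$ with a private state

$$U(\Phi_M\otimes\xi)U^\dagger,\qquad U=\sum_{j,k=1}^M[j]\otimes[k]\otimes U_{jk} \tag{3}$$

Here $\Phi_M$ is the maximally entangled state of Schmidt rank $M$, $\xi$ is a state of two shield systems held by the nodes, and the $U_{jk}$ are unitaries on the shields. This is equivalent to generating a secret key of size $M$ [8], [9], [31]. Entanglement generation is the case of trivial shields.

The power constraint is specified by an observable $G\ge0$ and a number $P$ above its least eigenvalue:

$$\mathrm{Tr}\,G\bar\rho\le P,\qquad \bar\rho=\frac1n\sum_{i=1}^n\rho_i \tag{4}$$

As in [13], we assume that $\mathrm{Tr}\,2^{-sG}<\infty$ for all $s>0$, and that $H(\mathcal N(\rho))$ is bounded on every set of inputs of bounded energy. Both assumptions are automatic in finite dimensions, where $G=0$ gives the unconstrained case.

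The supremum of the rates $\frac1n\log M$ achievable with $\varepsilon\to0$ is denoted by $K_\leftrightarrow(P)$ for secret key and by $Q_\leftrightarrow(P)$ for entanglement. Clearly $Q_\leftrightarrow\le K_\leftrightarrow$. Define

$$I_c(\rho)=H(\mathcal N(\rho))-H(\mathcal N^c(\rho)),\qquad I^*(P)=\sup_{\mathrm{Tr}\,G\rho\le P}I_c(\rho) \tag{5}$$

Both entropies are finite, since $H(\mathcal N^c(\rho))\le H(\rho)+H(\mathcal N(\rho))$.

### *B. The Source Model*

In this model all systems are finite dimensional. The nodes share many copies of a state $\rho_{AB}$, and the eavesdropper holds the system $Z$ of a purification $\psi_{ABZ}$. The largest rates per copy at which LOCC can produce maximally entangled states and private states are denoted by $E_D(\rho)$ and $K_D(\rho)$.

For a state $\rho$ of $k$ systems, define

$$E_R(A_1:\cdots:A_k)_\rho=\min_\sigma D(\rho\|\sigma),\qquad E_R^\infty(\rho)=\lim_{N\to\infty}\frac1N E_R(\rho^{\otimes N}) \tag{6}$$

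where $\sigma$ ranges over fully separable states, i.e., mixtures of $k$-fold product states.

We call $\rho_{AB}$ a *Hadamard state* if $\psi_{AZ}$ is separable. These are the states obtained by sending half of a pure state through a Hadamard channel [35, Proposition 7.1].

## III. Feedback in the Hadamard Channel

### *A. Two Motivating Examples*

The qubit erasure channel with erasure probability $p\le1/2$ is degradable. Its quantum capacity is $1-2p$ without assistance and $1-p$ with two-way assistance [4]. Hence a converse must use more than degradability.

Next, consider the completely dephasing qubit channel, whose capacity is zero. Sending half of a Bell pair through it creates a GHZ state among the nodes and the eavesdropper, for which $I(A;Y|Z)=1$. Hence the conditional mutual information used in [1] can grow too fast even on a Hadamard channel. We keep the structure of the argument and replace this quantity.

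### *B. Upper Bound*

For a positive trace-class operator $\rho$ shared by the nodes, let

$$\lambda(\rho)=\inf\{\mathrm{Tr}\,\omega:\ \rho\le\omega,\ \omega\in\mathrm{SEP}\} \tag{7}$$

where the cut always separates Node 1 from Node 2. For a state $\rho$, let $\Gamma(\rho)$ be the infimum of all $r$ for which there are positive operators $\rho_N$ with

$$\|\rho_N-\rho^{\otimes N}\|_1\to0,\qquad \lambda(\rho_N)\le2^{Nr}\ \text{ for all large }N \tag{8}$$

With the private state (3) we associate the projector $\Pi=U(\Phi_M\otimes 1)U^\dagger$, known as the privacy test [8], [31].

*Lemma 1:*

1) Neither $\lambda$ nor $\Gamma$ increases under LOCC. Separable states have $\lambda\le1$ and $\Gamma\le0$.
2) Every positive $\rho$ satisfies $\mathrm{Tr}\,\Pi\rho\le\lambda(\rho)/M$.
3) The output $\rho$ of an $(n,M,\varepsilon)$ protocol with $\varepsilon<1$ satisfies $\mathrm{Tr}\,\Pi\rho\ge1-\varepsilon$ and $\Gamma(\rho)\ge(1-\varepsilon)\log M-1$.

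*Proof:* See Appendix A. ■

Fix a reference input state $\tau$, and let

$$\beta=\mathcal N(\tau),\qquad\gamma=\mathcal N^c(\tau) \tag{9}$$

The converse uses the form (2) only through the next lemma.

*Lemma 2:* Let $\mathcal N$ be a Hadamard channel. For bounded operators $S$ on $Y$ and $T$ on $Z$, define

$$\tilde V=(S\beta^{1/2}\otimes T)V,\qquad\tilde{\mathcal N}(\cdot)=\mathrm{Tr}_Z\tilde V(\cdot)\tilde V^\dagger \tag{10}$$

Then, for every positive $\rho$ on $AX:B$ with $\lambda(\rho)<\infty$, the operator $\tilde{\mathcal N}(\rho)$ on $A:YB$ satisfies

$$\lambda(\tilde{\mathcal N}(\rho))\le\|S\|^2\,\|T\gamma T^\dagger\|\,\lambda(\rho) \tag{11}$$

*Proof:* See Appendix B. ■

Define the linear functional

$$L_\tau(\rho_X)=-\mathrm{Tr}\,\mathcal N(\rho_X)\log\beta+\mathrm{Tr}\,\mathcal N^c(\rho_X)\log\gamma \tag{12}$$

and observe that $L_\tau(\tau)=I_c(\tau)$. The following one-step inequality is the counterpart of [1, (182), (310)].

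*Theorem 1:* Let $\mathcal N$ be a Hadamard channel and let $H(\beta)$ and $H(\gamma)$ be finite. Let $\rho$ be a state on $AX:B$ with $\rho_X\le c\tau$ for some finite $c$. Then

$$\Gamma(\mathcal N(\rho))\le\Gamma(\rho)+L_\tau(\rho_X) \tag{13}$$

*Proof:* See Appendix C. ■

*Theorem 2:* Every $(n,M,\varepsilon)$ protocol over a Hadamard channel that obeys (4) satisfies

$$(1-\varepsilon)\log M\le nI_c(\bar\rho)+1 \tag{14}$$

*Proof:* Choose $\tau=\bar\rho$. Since $\rho_i\le n\bar\rho$, Theorem 1 applies to each channel use. By Lemma 1, $\Gamma$ is initially at most zero and does not grow between channel uses. Its final value is therefore at most

$$\sum_{i=1}^nL_{\bar\rho}(\rho_i)=nL_{\bar\rho}(\bar\rho)=nI_c(\bar\rho) \tag{15}$$

Part 3 of Lemma 1 gives (14). ■

*Remark 1:* For dephasing channels it suffices to compare the output with the state in which $u$ has been measured [14], [15]. For a general finite-dimensional Hadamard channel this comparison costs $H(u)-H(Z)$, which exceeds $I_c$ unless $\beta$ is diagonal in $u$. The proof of Lemma 2 removes the excess by measuring $u$ and then preparing a vector proportional to $\beta^{1/2}|u\rangle$. □

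### *C. Achievable Rates*

We restate the known result for coding without feedback.

*Theorem 3:* [12], [13] For a degradable channel that satisfies the assumptions following (4), entanglement can be transmitted at every rate below $I^*(P)$ under the constraint (4), with no classical communication.

### *D. Comparing the Achievable Rates and the Upper Bound*

*Theorem 4:* For every Hadamard channel,

$$Q_\leftrightarrow(P)=K_\leftrightarrow(P)=I^*(P) \tag{16}$$

*Proof:* Theorem 3 gives $Q_\leftrightarrow\ge I^*$. Dividing (14) by $n$ and letting $n\to\infty$, $\varepsilon\to0$ gives $K_\leftrightarrow\le I^*$. ■

*Remark 2:* Theorem 4 contains the amplifier result of [17] and the dephasing result of [19]. It also covers, for example, a bosonic mode in which one quadrature is displaced by classical noise of any distribution with finite variance. In that case $u$ is the conjugate quadrature. □

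As in [1], both nodes may transmit.

*Corollary 1:* Suppose each round provides one use of a forward Hadamard channel and one use of a backward Hadamard channel, with power constraints $P_1$ and $P_2$. Then the key and entanglement capacities per round equal $I_1^*(P_1)+I_2^*(P_2)$.

*Proof:* The definition of $\Gamma$ is symmetric in the nodes. Hence Theorem 1 applies to each channel, with its own average input as the reference state, and the two sums (15) add. Coding separately achieves this rate. ■

We next evaluate (16) for a peak-limited additive noise channel.

*Corollary 2:* Let the input have basis $|0\rangle,\dots,|d-1\rangle$, and let the channel apply the shift $|j\rangle\mapsto|j+k\rangle$ with probability $q_k$, $0\le k<m$. Then the unconstrained $Q_\leftrightarrow$ and $K_\leftrightarrow$ equal the Shannon capacity of the classical channel $j\mapsto j+k$.

*Proof:* The shifts are restrictions of cyclic shifts modulo $d+m-1$, which are diagonal in the Fourier basis. Hence (2) holds with $e_u=\sum_k\sqrt{q_k}\,e^{2\pi iuk/(d+m-1)}|k\rangle$.

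The function $I_c$ is concave by degradability, and it is invariant under $|j\rangle\mapsto e^{ij\theta}|j\rangle$. Averaging over $\theta$ shows that a diagonal input is optimal. For such an input, $\mathcal N(\rho)$ is diagonal with the distribution of $j+k$, and $\mathcal N^c(\rho)=\mathrm{diag}(q)$. Thus $I_c$ is the classical mutual information. ■

## IV. Feedback in the Source Model

We begin with a statement for any number of parties.

*Theorem 5:* For every finite-dimensional pure state on $A_0A_1\cdots A_k$,

$$E_R^\infty(A_0:A_1:\cdots:A_k)=H(A_0)+E_R^\infty(A_1:\cdots:A_k) \tag{17}$$

*Proof:* See Appendix D. ■

*Corollary 3:* Equation (1) holds for every pure state $\psi_{ABZ}$. In particular,

$$E_R^\infty(A:B)=H(B)-H(Z)+E_R^\infty(A:Z) \tag{18}$$

*Proof:* Let each of the three systems play the role of $A_0$ in (17). The left side does not change. Then use $H(Z)=H(AB)$, $H(B)=H(AZ)$ and $H(A)=H(BZ)$. ■

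### *A. Comparison with Achievable Rates*

*Theorem 6:* Every state $\rho_{AB}$ satisfies

$$H(B)-H(AB)\le E_D(\rho)\le K_D(\rho)\le H(B)-H(AB)+E_R^\infty(A:Z) \tag{19}$$

The two ends coincide if and only if $\rho$ is a Hadamard state. In that case

$$E_D(\rho)=K_D(\rho)=E_R^\infty(\rho)=H(B)-H(AB) \tag{20}$$

and this rate is achieved with one-way communication.

*Proof:* The first inequality is the one-way hashing bound [32]. The last is the bound $K_D\le E_R^\infty$ of [31], combined with (18). By [33], $E_R^\infty(A:Z)$ vanishes exactly when $\psi_{AZ}$ is separable. ■

*Remark 3:* Adjoining a separable state does not change $E_R^\infty$. Hence (18) also shows that $E_R^\infty(\rho\otimes\xi)=E_R^\infty(\rho)+E_R^\infty(\xi)$ for every Hadamard state $\rho$ and every bipartite state $\xi$. □

### *B. Relation to Conditional Mutual Information*

Equation (18) shows how $E_R^\infty$ is related to the quantity used in the classical converse.

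*Theorem 7:* Let $Z$ purify a state $\rho_{ABC}$. Then

$$I(A;C|B)=\big[E_R^\infty(A:BC)-E_R^\infty(A:B)\big]+\big[E_R^\infty(A:ZC)-E_R^\infty(A:Z)\big] \tag{21}$$

*Proof:* Apply (18) to the partitions $(A,BC,Z)$ and $(A,B,ZC)$:

$$E_R^\infty(A:BC)-E_R^\infty(A:Z)=H(BC)-H(ABC) \tag{22}$$

$$E_R^\infty(A:B)-E_R^\infty(A:ZC)=H(B)-H(AB) \tag{23}$$

Subtracting (23) from (22) gives (21). ■

*Remark 4:* Both brackets in (21) are nonnegative. Dropping the second one gives the inequality that [25] derived from state redistribution. □

Let $E_\to(C:A)=\min_\sigma\sup_{\mathcal M}D(\mathcal M(\rho_{AC})\|\mathcal M(\sigma))$. Here $\sigma$ is a separable state, and $\mathcal M$ measures $C$ first and then measures $A$ in a way that may depend on the outcome. Let $E_\to^\infty$ be its regularization. Li and Winter [26, Theorems 1 and 2] proved that $E_\to^\infty\ge E_\to$ and that every tripartite state satisfies

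$$E_R^\infty(A:BC)-E_R^\infty(A:B)\ge E_\to^\infty(C:A) \tag{24}$$

They deduced $E_{sq}\ge\frac12E_\to^\infty$; see also [27]. Here $E_{sq}(A:C)=\frac12\inf I(A;C|B)$ is the squashed entanglement, with the infimum taken over extensions $\rho_{ABC}$.

*Corollary 4:* Every bipartite state satisfies

$$E_{sq}(A:C)\ge E_\to^\infty(C:A)\ge E_\to(C:A) \tag{25}$$

and the coefficient $1$ cannot be increased.

*Proof:* Inequality (24) applies to both brackets in (21), so $I(A;C|B)\ge2E_\to^\infty(C:A)$ for every extension. For $\Phi_M$ we have $E_{sq}=\log M$ and $E_\to=\log(M+1)-1$ [26], and the ratio tends to $1$. ■

## V. Alternative Proof of Theorem 4 and the Strong Converse

In this section the channel is finite dimensional with input dimension $d$, and there is no power constraint. We follow $\lambda$ through the protocol directly, without taking many copies.

*Theorem 8:* For every such Hadamard channel and every $R>I^*$, there is a $c>0$ such that all $(n,M,\varepsilon)$ protocols with $M\ge2^{nR}$ satisfy $1-\varepsilon\le2^{-cn}$.

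*Proof:* Let $\tau$ have full rank, and take functions of $\beta$ and $\gamma$ on their supports. The range of $V$ lies in the tensor product of these supports. Hence the family

$$V_w=(\beta^{w/2}\otimes\gamma^{-w/2})V,\qquad w\in\mathbb C \tag{26}$$

satisfies $V_0=V$.

Purify the initial state, and replace each LOCC operation by an isometric dilation whose environment is never used again. Let $\Psi_w$ be the final vector when every use of $V$ is replaced by $V_w$. It is a finite sum of fixed vectors multiplied by exponentials $e^{aw}$ with real $a$. Hence it is analytic in $w$ and bounded on vertical strips.

On the line $\mathrm{Re}\,w=1$, the operator $V_w$ has the form (10) with $S=\beta^{(w-1)/2}$ and $T=\gamma^{-w/2}$. Here $\|S\|=\|T\gamma T^\dagger\|=1$. By Lemmas 1 and 2, $\lambda$ stays at most $1$ throughout the modified protocol. Therefore

$$\|\Pi\Psi_w\|^2\le1/M,\qquad\mathrm{Re}\,w=1 \tag{27}$$

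For $s>0$, multiplying operator norms gives

$$\|\Pi\Psi_w\|^2\le\kappa(s)^n,\qquad\mathrm{Re}\,w=-s,\qquad\kappa(s)=\|V^\dagger(\beta^{-s}\otimes\gamma^s)V\| \tag{28}$$

The three-lines theorem at $w=0$ now yields

$$1-\varepsilon\le\|\Pi\Psi_0\|^2\le\left(\kappa(s)^nM^{-s}\right)^{1/(1+s)} \tag{29}$$

Let $L=V^\dagger(-\log\beta\otimes1+1\otimes\log\gamma)V$. The operator in the definition of $\kappa(s)$ is $1+s(\ln2)L+O(s^2)$. Hence $\frac1s\log\kappa(s)$ tends to the largest eigenvalue of $L$ as $s\downarrow0$.

It remains to choose $\tau$. Pick $\delta>0$ with $I^*+\delta d<R$, and let $\tau$ maximize $I_c(\tau)+\delta\ln\det\tau$. The maximum is attained at a state of full rank, because $I_c$ is bounded and continuous.

The supports of $\beta$ and $\gamma$ are the same for all inputs of full rank. Hence $I_c$ is differentiable at $\tau$, with derivative $\mathrm{Tr}\,L\Delta$ in any traceless Hermitian direction $\Delta$. Stationarity gives

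$$L+\delta\tau^{-1}=\nu1 \tag{30}$$

for some real $\nu$. Multiplying by $\tau$ and taking the trace, we find $\nu=I_c(\tau)+\delta d<R$. By (30), $L\le\nu1$. Hence $\log\kappa(s)<sR$ for some $s>0$, and (29) proves the theorem with $c=(sR-\log\kappa(s))/(1+s)$. ■

## VI. Conclusion

We have studied the value of public feedback when the eavesdropper can be simulated by a measurement at the legitimate receiver. For the channel model, each use raises a suitable measure of entanglement by at most a linear function of the input, and these increments sum to the coherent information of the average input. Hence codes that ignore feedback are optimal for every Hadamard channel. For the source model, the gap between the hashing bound and the regularized relative entropy bound is exactly the regularized relative entropy of entanglement between Node 1 and the eavesdropper. Outside the Hadamard class this gap is positive, and our results do not determine how much of it two-way protocols can attain.

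## Appendix A
## Proof of Lemma 1

An LOCC operation preserves order, trace and the cone $\mathrm{SEP}$, so it does not increase $\lambda$. Its tensor powers are again LOCC and contract the trace distance, so it does not increase $\Gamma$. For a separable state take $\omega=\rho$ in (7) and $\rho_N=\rho^{\otimes N}$ in (8). This proves part 1.

For part 2, write vectors of the two nodes as $a=\sum_j|j\rangle\otimes a_j$ and $b=\sum_j|j\rangle\otimes b_j$. Then

$$\|\Pi(a\otimes b)\|=\frac1{\sqrt M}\Big\|\sum_jU_{jj}^\dagger(a_j\otimes b_j)\Big\|\le\frac1{\sqrt M}\sum_j\|a_j\|\|b_j\|\le\frac{\|a\|\|b\|}{\sqrt M} \tag{31}$$

By linearity and continuity, $\mathrm{Tr}\,\Pi\omega\le\mathrm{Tr}\,\omega/M$ on $\mathrm{SEP}$. Part 2 follows from (7).

For part 3, the state (3) passes the test $\Pi$ with certainty. Monotonicity of fidelity under this measurement gives $\mathrm{Tr}\,\Pi\rho\ge1-\varepsilon$.

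Fix $0<f<1-\varepsilon$ and let $k=\lceil Nf\rceil$. Apply the test to each of $N$ copies, and let $F_N$ be the projector onto the event that at least $k$ tests are passed. By the law of large numbers, $\mathrm{Tr}\,F_N\rho^{\otimes N}\to1$.

For a set $\mathcal I$ of $k$ copies, let $\Pi_{\mathcal I}$ be the product of their tests. It is a privacy test of key size $M^k$, with the other copies counted as shields. These projectors commute, and $F_N\le\sum_{\mathcal I}\Pi_{\mathcal I}$. For any sequence as in (8), part 2 gives

$$\mathrm{Tr}\,F_N\rho_N\le2^NM^{-Nf}2^{Nr} \tag{32}$$

The left side tends to $1$, so $r\ge f\log M-1$. Letting $f\uparrow1-\varepsilon$ completes the proof.

## Appendix B
## Proof of Lemma 2

We use the following form of the Cauchy–Schwarz inequality.

*Lemma 3:* Let $v_u\in\mathcal H$ and $z_u\in\mathcal K$ be square-integrable families of vectors, and let $\psi=\int v_u\otimes z_u\,d\mu$. Then

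$$\mathrm{Tr}_{\mathcal K}[\psi]\le\Big\|\int[z_u]\,d\mu\Big\|\int[v_u]\,d\mu \tag{33}$$

*Proof:* Define $\Lambda:L^2(\mu)\to\mathcal K$ by $\Lambda f=\int f(u)z_u\,d\mu$. Then $\Lambda\Lambda^\dagger=\int[z_u]\,d\mu$. Given $y\in\mathcal H$, let $f(u)=\langle y|v_u\rangle$. The expectation of the left side of (33) in $y$ is $\|\Lambda f\|^2$, and that of the right side is $\|\Lambda\|^2\|f\|^2$. ■

Write $\tau=\sum_j[\phi_j]$ and let $p(u)=\sum_j|(W\phi_j)(u)|^2$. From (2),

$$\gamma=\int p(u)[e_u]\,d\mu,\qquad\mathrm{Tr}\,\beta1_\Omega=\int_\Omega p\,d\mu \tag{34}$$

for every measurable set $\Omega$, where $1_\Omega$ is multiplication by its indicator. Let $\beta=\sum_k\beta_k[f_k]$ be a spectral decomposition. The second identity in (34) implies

$$\sum_k\beta_k|f_k(u)|^2=p(u)\quad\text{almost everywhere} \tag{35}$$

Hence, for almost every $u$ with $p(u)>0$,

$$b_u=p(u)^{-1/2}\sum_k\sqrt{\beta_k}\,\overline{f_k(u)}\,f_k \tag{36}$$

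is a unit vector in $Y$. For all other $u$, let $b_u$ be a fixed unit vector. Expanding in the $f_k$, we find that every $f\in L^2(\mu)$ satisfies

$$\beta^{1/2}f=\int f(u)\sqrt{p(u)}\,b_u\,d\mu \tag{37}$$

Now let $A'$ be any auxiliary system and let $\phi\in A'\otimes X$. The vector $W\phi$ is a function $u\mapsto a_u\in A'$ with $\int\|a_u\|^2d\mu=\|\phi\|^2$. From (2), (10) and (37),

$$\tilde V\phi=\int(a_u\otimes Sb_u)\otimes\sqrt{p(u)}\,Te_u\,d\mu \tag{38}$$

Apply Lemma 3 with $z_u=\sqrt{p(u)}\,Te_u$. By (34), $\int[z_u]\,d\mu=T\gamma T^\dagger$. With $c=\|T\gamma T^\dagger\|$ we obtain

$$\tilde{\mathcal N}([\phi])\le c\int[a_u]\otimes[Sb_u]\,d\mu=c\,\mathcal M([\phi]) \tag{39}$$

Here $\mathcal M$ is the completely positive map that applies $W$, measures $u$ and prepares $[Sb_u]$. It does not depend on $\phi$ or $A'$. Hence $c\mathcal M-\tilde{\mathcal N}$ is completely positive.

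The formula for $\mathcal M$ in (39) shows that it maps $[\phi]_{AX}\otimes[b]_B$ into $\mathrm{SEP}(A:YB)$ and multiplies its trace by at most $\|S\|^2$. By linearity and continuity, the same holds for every $\omega\in\mathrm{SEP}(AX:B)$. If $\rho\le\omega$, then

$$\tilde{\mathcal N}(\rho)\le\tilde{\mathcal N}(\omega)\le c\,\mathcal M(\omega),\qquad\mathrm{Tr}\,\mathcal M(\omega)\le\|S\|^2\,\mathrm{Tr}\,\omega \tag{40}$$

Taking the infimum over $\omega$ proves (11).

## Appendix C
## Proof of Theorem 1

We may assume $\Gamma(\rho)<\infty$. Let

$$h_Y=-\mathrm{Tr}\,\mathcal N(\rho_X)\log\beta,\qquad h_Z=-\mathrm{Tr}\,\mathcal N^c(\rho_X)\log\gamma \tag{41}$$

Since $\rho_X\le c\tau$, we have $0\le h_Y\le cH(\beta)$ and $0\le h_Z\le cH(\gamma)$. Thus both are finite.

Fix $\delta>0$. Let $J_Y$ project onto the eigenvectors of $\beta^{\otimes N}$ with eigenvalue at least $2^{-N(h_Y+\delta)}$. Let $J_Z$ project onto those of $\gamma^{\otimes N}$ with eigenvalue at most $2^{-N(h_Z-\delta)}$. The weak law of large numbers, applied to the observables $-\log\beta$ and $-\log\gamma$, gives

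$$\mathrm{Tr}\,J_Y\mathcal N(\rho_X)^{\otimes N}\to1,\qquad\mathrm{Tr}\,J_Z\mathcal N^c(\rho_X)^{\otimes N}\to1 \tag{42}$$

Apply Lemma 2 to the Hadamard channel $\mathcal N^{\otimes N}$ with reference state $\tau^{\otimes N}$, choosing $S=J_Y(\beta^{\otimes N})^{-1/2}$ and $T=J_Z$. Then

$$\tilde V=(J_Y\otimes J_Z)V^{\otimes N},\qquad\|S\|^2\,\|T\gamma^{\otimes N}T^\dagger\|\le2^{N(h_Y-h_Z+2\delta)} \tag{43}$$

Let $\Psi$ purify $\rho^{\otimes N}$. Since $1-J_Y\otimes J_Z\le(1-J_Y)+(1-J_Z)$, equation (42) implies $\|\tilde V\Psi-V^{\otimes N}\Psi\|\to0$. Consequently,

$$\|\tilde{\mathcal N}(\rho^{\otimes N})-\mathcal N(\rho)^{\otimes N}\|_1\to0 \tag{44}$$

Take $r>\Gamma(\rho)$ and a sequence $\rho_N$ as in (8). The map $\tilde{\mathcal N}$ is completely positive and trace non-increasing, so it contracts the trace norm. Together with (44), (11) and (43), this gives

$$\|\tilde{\mathcal N}(\rho_N)-\mathcal N(\rho)^{\otimes N}\|_1\to0,\qquad\lambda(\tilde{\mathcal N}(\rho_N))\le2^{N(r+h_Y-h_Z+2\delta)} \tag{45}$$

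for all large $N$. Hence $\Gamma(\mathcal N(\rho))\le r+L_\tau(\rho_X)+2\delta$. Letting $r\downarrow\Gamma(\rho)$ and $\delta\downarrow0$ proves (13).

## Appendix D
## Proof of Theorem 5

Let $\psi$ be the pure state and $\rho$ its marginal on $A_1\cdots A_k$, so that $H(\rho)=H(A_0)$. Mixing in a small multiple of the identity shows that the minimum in (6) equals the infimum over fully separable states of full rank. We use only such states.

We first recall the lower bound of [23]. Let $\omega$ be a fully separable state on $A_0\cdots A_k$, and let $\sigma=\mathrm{Tr}_{A_0}\omega$. Separability gives $\omega\le1\otimes\sigma$. Since the logarithm is operator monotone,

$$D([\psi]\|\omega)=-\langle\psi|\log\omega|\psi\rangle\ge-\mathrm{Tr}\,\rho\log\sigma=H(\rho)+D(\rho\|\sigma) \tag{46}$$

The state $\sigma$ is fully separable. Applying (46) to tensor powers shows that the left side of (17) is at least the right side.

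We next prove the reverse inequality. Let $\sigma$ be any fully separable state of full rank on $A_1\cdots A_k$, and let

$$h=-\mathrm{Tr}\,\rho\log\sigma=H(\rho)+D(\rho\|\sigma) \tag{47}$$

Fix $\delta>0$. Let $J$ project onto the eigenvectors of $\sigma^{\otimes N}$ with eigenvalue at least $2^{-N(h+\delta)}$. By the law of large numbers, $\|J\psi^{\otimes N}\|\to1$. Hence the unit vector $\psi_N=J\psi^{\otimes N}/\|J\psi^{\otimes N}\|$ satisfies

$$t_N=\tfrac12\big\|[\psi_N]-[\psi]^{\otimes N}\big\|_1\to0 \tag{48}$$

Write $\sigma^{\otimes N}=\sum_jq_j[v_j]$, where $q$ is a probability vector and each $v_j$ is a unit product vector across $A_1^N:\cdots:A_k^N$. Define

$$\chi=(\sigma^{\otimes N})^{-1}\psi_N,\qquad a_j=(1\otimes\langle v_j|)\chi\in A_0^N \tag{49}$$

Then $\psi_N=\sigma^{\otimes N}\chi=\sum_jq_j\,a_j\otimes v_j$. Lemma 3, with $\mathcal K=\mathbb C$ and $z_j=\sqrt{q_j}$, gives

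$$[\psi_N]\le\omega_N=\sum_jq_j[a_j]\otimes[v_j] \tag{50}$$

The operator $\omega_N$ is fully separable across all $k+1$ parties. Since $\psi_N$ lies in the range of $J$,

$$\mathrm{Tr}\,\omega_N=\langle\chi|\sigma^{\otimes N}|\chi\rangle=\langle\psi_N|(\sigma^{\otimes N})^{-1}|\psi_N\rangle\le2^{N(h+\delta)} \tag{51}$$

For states $\xi\le c\,\xi'$, operator monotonicity gives $D(\xi\|\xi')\le\log c$. Hence (50) and (51) imply

$$E_R([\psi_N])\le N(h+\delta) \tag{52}$$

We now use asymptotic continuity [34, Lemma 7]. If two states on a space of dimension $\ell$ are at trace distance $t$, their values of $E_R$ differ by at most $t\log\ell+2$. Here $\log\ell$ is linear in $N$, so (48) and (52) give

$$E_R([\psi]^{\otimes N})\le N(h+\delta)+o(N) \tag{53}$$

Divide by $N$, let $N\to\infty$ and $\delta\downarrow0$, and take the infimum over $\sigma$. By (47),

$$E_R^\infty([\psi])\le H(\rho)+E_R(\rho) \tag{54}$$

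Finally, apply (54) to $\psi^{\otimes m}$, divide by $m$ and let $m\to\infty$. This replaces $E_R(\rho)$ by $E_R^\infty(\rho)$ and completes the proof.
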